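\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\calD{\mathcal{D}}
\def\calF{\mathcal{F}}
\def\calP{\mathcal{P}}
\def\calW{\mathcal{W}}
\def\calX{\mathcal{X}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}

\title{Multivariate interpolation at all bandwidths: the Beurling--Kahane problem and affine sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

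\begin{abstract}
Consider a separated set $\calX\subset\R^d$ and the exponentials whose frequencies lie in it. We determine when they form a Riesz sequence on every ball, however small, or equivalently, when $\calX$ is a set of interpolation for every positive bandwidth. For $d=1$, a theorem of Beurling and Kahane says that this happens exactly when the upper uniform density of $\calX$ is zero. That criterion is false for $d\geq 2$. We prove that the correct one is the vanishing of $d$ densities, the $k$-th of which counts the points of $\calX$ lying arbitrarily close to large $k$-dimensional discs. No rate of decay is required. For subsets of $\Z^d$, the condition is zero uniform density along each lattice direction. We deduce a necessary and sufficient condition for a translation invariant dispersive equation on the torus to be observable from every open set in every time. The main step is the construction of a bandlimited multiplier that concentrates an arbitrary sparse measure near a single hyperplane.
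\end{abstract}

\medskip
\noindent
{\bf 2020 Math Subject Classification:} 42B10, 42C15, 41A05, 93B07

\section{Introduction}

\subsection{Motivation}

Some sets of nodes are so sparse that any measure on them can be stably recovered from an arbitrarily narrow band of its Fourier transform. Such sets appear in the theory of lacunary series, in super-resolution, and in the control of dispersive equations. In one variable they have been understood since the work of Beurling and Kahane. This paper identifies them in every dimension.

Let $\calX\subset\R^d$ be {\it separated}, meaning that the distances between its points have a positive lower bound. Let $B_m$ be the closed ball of radius $m$ centered at the origin. For a finitely supported $u\colon\calX\to\C$, set
\[
\hat u(\omega):=\sum_{x\in\calX}u_x e^{-2\pi i\omega\cdot x},\qquad
\calF_{B_m,\calX}u:=\hat u\,\big|_{B_m},\qquad
\sigma_{\min}(\calF_{B_m,\calX}):=\inf_{|u|_2=1}\|\hat u\|_{L^2(B_m)}.
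\]
Separation makes this operator bounded on $\ell^2(\calX)$. Hence $\sigma_{\min}(\calF_{B_m,\calX})>0$ says that the exponentials form a Riesz sequence in $L^2(B_m)$. By duality, it also says that every sequence in $\ell^2(\calX)$ is interpolated by a function in the Paley--Wiener space $\calW(B_m)$, which consists of the $L^2$ functions with spectrum in $B_m$. We call $\calX$ {\it stable at all bandwidths} if this holds for every $m>0$. Translating the ball only changes the phases of $u$, so the exponentials are then a Riesz sequence on every nonempty bounded open set.

For $d=1$, the theorem of Beurling and Kahane \cite{beurling,kahane} states that an upper uniform density below $2m$ is sufficient for interpolation, and that a density of at most $2m$ is necessary. In particular, $\calX$ is stable at all bandwidths if and only if its upper uniform density is zero. For $d\geq2$, Landau \cite{landau} proved that the necessary condition survives. The sufficient one does not, as the set $\Z\times\{0\}\subset\R^2$ shows. Kahane \cite{kahane} gave multivariate sufficient conditions based on splitting $\calX$ into finitely many well separated sets. They lie behind the classical controllability theorems for Schr\"odinger and plate equations \cite{haraux,jaffard,komornik}. We refer to \cite{ou,oubook} for the theory in several variables. As far as we know, the gap between the necessary and the sufficient conditions has stayed open in every dimension $d\geq2$, even for subsets of $\Z^2$.

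We share the use of bandlimited multipliers and hyperplane geometry with the method that Li \cite{li} used to estimate $\sigma_{\min}$ for finite clustered configurations. It tests a measure against a product of bandlimited factors. One factor removes the distant nodes, a second is a polynomial in plane waves and handles the nearby nodes hyperplane by hyperplane, and a third is a kernel that supplies decay. Our multiplier also has three factors, but the second plays the opposite role. It will peak on one hyperplane instead of vanishing on many, which lowers the dimension of the problem by one.

\subsection{Geometric concepts}

A {\it $k$-disc} of radius $R$ is a closed ball of radius $R$ inside a $k$-dimensional affine subspace. The closed $\delta$-neighborhood of a set $E$ is denoted $E^\delta$. A {\it slab of half-width $\epsilon$} is a set $H^\epsilon$, where $H$ is an affine hyperplane.

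\begin{definition}
For $1\leq k\leq d$, let $N_k(R,\delta)$ be the largest number of points of $\calX$ in $E^\delta$, as $E$ ranges over all $k$-discs of radius $R$. The $k$-th {\it section density} of $\calX$ is
\[
\calD_k(\calX):=\limsup_{R\to\infty}\,\lim_{\delta\to0}\frac{N_k(R,\delta)}{R^k}.
\]
\end{definition}

Up to normalization, $\calD_d$ is the upper uniform density. For $k<d$ the order of the limits matters. The density $\calD_k$ only detects points that lie asymptotically {\it on} a $k$-plane. A set can have positive density in a tube of width one and still have $\calD_1=0$.

\subsection{Main results and organization}

Section \ref{sec:necessary} treats a {\it fixed bandwidth}. Theorem \ref{thm:necessary} shows that interpolation at bandwidth $m$ forces $\calD_k(\calX)\lesssim m^k$ for every $k$. Proposition \ref{prop:ovals} shows that small positive section densities are not enough for a converse.

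Section \ref{sec:main} treats {\it all bandwidths}. Our main result, Theorem \ref{thm:main}, is that for every separated $\calX\subset\R^d$,
\[
\calX\text{ is stable at all bandwidths}\quad\Longleftrightarrow\quad
\calD_1(\calX)=\calD_2(\calX)=\dots=\calD_d(\calX)=0 .
\]
It follows from Theorem \ref{thm:reduction}, a quantitative statement which reduces the interpolation problem for a sparse set to the same problem for its thin slabs.

Section \ref{sec:lattice} treats {\it lattice nodes}. Theorem \ref{thm:dispersive} characterizes the dispersion relations on $\Z^d$ that are observable from every open subset of space-time. Corollary \ref{cor:lattice} characterizes the spectra $E\subset\Z^d$ for which the $L^2$ norm of a Fourier series is controlled by its norm on any open set.

The proofs are in Sections \ref{sec:proofthm} and \ref{sec:prooflem}. They are self-contained, apart from Cauchy's estimates and Hadamard's three lines theorem.

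\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $|u|_2$ for the $\ell^2$ norm, $\|\mu\|$ for the mass of a positive measure, and $\nabla^2$ for the Laplacian. For $z,z'\in\C^d$, the product $z\cdot z'=\sum_j z_jz_j'$ is bilinear. The torus is $\T^d=\R^d/\Z^d$, and $\hat f(\omega)=\int f(x)e^{-2\pi i\omega\cdot x}\,dx$. We set $\sigma_{\min}=\infty$ for the empty set. In Section \ref{sec:main} and the corresponding proofs, $C$ and $c$ are positive constants that depend only on $d$ and may change from line to line.

We fix a Schwartz function $\varphi$ on $\R^d$ such that $\hat\varphi\geq0$, $\supp\hat\varphi\subset B_{1/2}$, and $\varphi(0)=1$. Then $|\varphi|\leq1$ and $|\varphi(x)|\geq1-\pi|x|$.

\section{Fixed bandwidth and necessary densities}
\label{sec:necessary}

The easy half of the characterization is a dimension count. It is proved in Section \ref{proof:necessary}.

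\begin{theorem}[Necessary section densities]
\label{thm:necessary}
Let $\calX\subset\R^d$ be separated and $m>0$. If $\sigma_{\min}(\calF_{B_m,\calX})>0$, then $\calD_k(\calX)\leq(4\pi em)^k$ for each $k\in\{1,\dots,d\}$.
\end{theorem}

For $k=d$ this is a weak form of Landau's theorem \cite{landau}, which has the sharp constant. The other cases express the same obstruction inside a subspace. The one-dimensional theory might suggest that the converse holds with smaller constants. It does not, as the next result shows. Its proof is in Section \ref{proof:ovals}.

\begin{proposition}
\label{prop:ovals}
There is a $\Delta>0$ with the following property. For every $\theta>0$, some set $\calX\subset\R^2$ with separation at least $\Delta$ satisfies $\calD_1(\calX)\leq\theta$, $\calD_2(\calX)\leq\theta$, and $\sigma_{\min}(\calF_{B_{1/10},\calX})=0$.
\end{proposition}

The nodes in this example lie on a periodic algebraic curve of very small curvature. Thus curved varieties matter at a fixed bandwidth. Our main theorem says that only flat obstructions remain when all bandwidths are considered together.

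\section{All bandwidths and hyperplane localization}
\label{sec:main}

The main construction starts from a sparse measure with completely arbitrary masses. We look for a multiplier of bandwidth one that concentrates it on a slab far thinner than one. The uncertainty principle rules this out for Lebesgue measure, so sparsity has to be converted into resolution. We do this with weighted polynomials.

In the next five lemmas, $\mu$ is a probability measure on $\R^d$ with $s$ atoms and no other mass, $K$ and $D$ are positive integers, and $L\geq1$. Let $\calP_D$ be the space of complex polynomials of degree at most $D$ in each variable. For $b>0$, define
\[
w(x)=w_b(x):=\Big(\int e^{-2Kb|x-t|^2}\,d\mu(t)\Big)^{1/(2K)},\qquad
\|p\|_b:=\sup_{x\in\R^d}|p(x)|\,w_b(x).
\]
For $y\in\R^d$, let $T_yp(x):=p(x+iy)$. The quantity
\[
\Gamma(b):=\max\big\{\|T_yp\|_b\colon p\in\calP_D,\ \|p\|_b=1,\ |y|\leq L\big\}
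\]
measures how quickly the weighted polynomials can oscillate. It is continuous in $b$. Indeed, $\calP_D$ is finite dimensional, and $w_b(x)$ is jointly continuous with Gaussian decay, locally uniformly in $b$. Since $T_{y+y'}=T_yT_{y'}$, we also have
\begin{equation}
\label{eq:semigroup}
\Gamma(b)\leq e\quad\Longrightarrow\quad\|T_yp\|_b\leq e^{1+|y|/L}\|p\|_b\quad\text{for all }y\in\R^d,\ p\in\calP_D.
\end{equation}

The purpose of the Gaussian is that a weighted polynomial can be compared, near any point, with an entire function.

\begin{lemma}
\label{lem:weights}
Let $p\in\calP_D$ with $\|p\|_b=1$. For $x\in\R^d$, set $a:=\nabla\log w(x)$ and
\[
F_{p,x}(z):=w(x)\,p(x+z)\,e^{a\cdot z-b\,z\cdot z},\qquad z\in\C^d.
\]
For all $\zeta,y\in\R^d$, we have
\begin{equation}
\label{eq:weights}
w(x+\zeta)\geq w(x)e^{a\cdot\zeta-b|\zeta|^2}\quad\text{and}\quad
|F_{p,x}(\zeta+iy)|\leq e^{b|y|^2}\|T_yp\|_b .
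\end{equation}
Moreover, $\Phi_p(y):=\log\|T_yp\|_b+b|y|^2$ is convex on $\R^d$, and $\Phi_p(0)=0$.
\end{lemma}

The next lemma gives two growth estimates. The first says that $\Gamma(b)$ is close to one when the Gaussian is very wide.

\begin{lemma}
\label{lem:growth}
Suppose that $\supp\mu\subset B_R$ and $D,L\leq R$.
\begin{enumerate}
\item[(a)] We have $\Gamma(D/R^2)\leq\exp(9d^2DL/R)$.
\item[(b)] If $\Gamma(b)\leq e$, then every $p\in\calP_D$ with $\|p\|_b\leq1$ satisfies
\[
|p(x)|\leq s^{1/(2K)}\Big(\frac{CR}{D}\Big)^{dD}\Big(1+\frac{|x|}R\Big)^{dD}\quad\text{for all }x\in\R^d.
\]
\end{enumerate}
\end{lemma}

In the other direction, fast oscillation is unavoidable once the degree exceeds a multiple of $s^{1/d}$. This is where sparsity enters.

\begin{lemma}
\label{lem:fekete}
If $bL^2\leq1$ and $\Gamma(b)\leq e$, then $D\leq C s^{1/d}/(bL^2)$.
\end{lemma}

The proof counts weighted Fekete points, a familiar tool in density problems; see for instance \cite{lev}. The difficulty is that these points need not be close to the atoms of $\mu$. We show that they are close on average, because the Laplacian has trace zero on $\calP_D$. This step is modeled on the equality between the Hilbert--Schmidt norms of the real and imaginary parts of a Volterra operator \cite{gohberg}. It is the reason that the lemma has no logarithmic loss, and hence that our theorems need no rate of decay.

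Between these two extremes there is a $b$ with $\Gamma(b)=e$. For that value, some weighted polynomial looks like a plane wave near a point where its modulus is largest.

\begin{lemma}
\label{lem:wave}
Suppose that $bL^2\leq\frac18$ and $\Gamma(b)=e$. Then there exist $q\in\calP_D$ with $\|q\|_b=1$ and $x_*,\xi\in\R^d$ with $\frac1{2L}\leq|\xi|\leq\frac2L$ such that
\[
\big|q(x_*+\zeta)\,w(x_*+\zeta)-e^{-i\xi\cdot\zeta}\big|\leq16\sqrt b\,|\zeta|\quad\text{for all }\zeta\in\R^d.
\]
\end{lemma}

Products of $K$ copies of $q$ and $\bar q$ then imitate a Dirichlet kernel in the direction $\xi$. Here $\bar q$ is the polynomial with conjugate coefficients.

\begin{lemma}
\label{lem:peak}
Let $L$ be an integer that is sufficiently large in terms of $d$, and let $K=L^2$, $b\leq L^{-6}$, and $0<\epsilon<1$. For $q,x_*,\xi$ as in Lemma \ref{lem:wave}, set
\[
P:=\frac1{K+1}\sum_{j=0}^Kq^j\,\bar q^{\,K-j},\qquad f(x):=\varphi(x-x_*)P(x),\qquad
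S:=\{x\colon|\xi\cdot(x-x_*)|\leq\epsilon|\xi|\}.
\]
Then
\[
\int_{\R^d}|f|^2w^{2K}\geq\frac cL\quad\text{and}\quad\int_{\R^d\setminus S}|f|^2w^{2K}\leq\frac{C}{(\epsilon L)^2}.
\]
\end{lemma}

These lemmas are proved in Sections \ref{proof:weights}--\ref{proof:peak}. The function $w^{2K}$ is an average of translates of $\mu$, so some translate of $f$ concentrates $\mu$ itself. Multiplying by a window gives the following result, proved in Section \ref{proof:localization}. The second measure $\nu$ represents an error term.

\begin{proposition}[Hyperplane localization]
\label{prop:localization}
For each $d\geq1$ there is a $C_0>0$, and for each $\epsilon\in(0,1)$ a $\theta=\theta(d,\epsilon)>0$, with the following property. Let $R>0$, and let $\mu\neq0$ be a finitely supported positive measure on $\R^d$ that has at most $\theta R^d$ atoms in every ball of radius $R$. Let $\nu$ be a positive Borel measure with $\|\nu\|\leq e^{-C_0R}\|\mu\|$. Then there exist a Schwartz function $g\in\calW(B_1)$ and a slab $S$ of half-width $\epsilon$ such that
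\[
\int_{\R^d\setminus S}|g|^2\,d\mu+\int_{\R^d}|g|^2\,d\nu<\epsilon\int_{\R^d}|g|^2\,d\mu .
\]
\end{proposition}

We can now state the two main theorems. They are proved in Sections \ref{proof:reduction} and \ref{proof:main}.

\begin{theorem}[Reduction to thin slabs]
\label{thm:reduction}
For $1\leq k\leq d$ and $m,\Delta,\delta,\sigma>0$, there is a $\theta>0$, depending only on these parameters, for which the following holds. Let $A\subset\R^d$ be an affine subspace of dimension $k$, and let $\calX\subset A^{\delta/2}$ have separation at least $\Delta$. Assume that:
\begin{enumerate}
\item[(a)] $\sigma_{\min}(\calF_{B_{m/2},\,\calX\cap H^\delta})\geq\sigma$ for every affine subspace $H\subset A$ of dimension $k-1$;
\item[(b)] for some $R>0$, at most $\theta R^k$ points of $\calX$ project orthogonally into any one $k$-disc of radius $R$ in $A$.
\end{enumerate}
Then $\sigma_{\min}(\calF_{B_m,\calX})\geq e^{-CmR}$, where $C$ depends only on $d$.
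\end{theorem}

\begin{theorem}[Interpolation at all bandwidths]
\label{thm:main}
A separated set $\calX\subset\R^d$ is stable at all bandwidths if and only if $\calD_k(\calX)=0$ for every $k\in\{1,\dots,d\}$.
\end{theorem}

Let us compare these with earlier results. For $d=1$, Theorem \ref{thm:main} is the zero density case of the Beurling--Kahane theorem. Ingham's inequality \cite{ingham} and its multivariate forms \cite{kahane,ou,li} require a separation of order $1/m$. The localization lemma of Li \cite{li} allows closer nodes, provided that for some $R$ every ball of radius $R$ contains at most $cmR$ of them. That bound is linear in $R$ in every dimension. For $k=d$, Theorem \ref{thm:reduction} allows $\theta R^d$ nodes, which is the order of Landau's necessary condition. The price is that $\theta$ depends on the behavior of the slabs, and Proposition \ref{prop:ovals} indicates why a density threshold alone cannot suffice. The results of \cite{li} and of Diab--Batenkov \cite{diab} on nearly colliding nodes address a different question, since our nodes are separated.

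The idea of confining a support to a line by a multiplier of small bandwidth appears in Cohen's work on discrete Cantor sets in $(\Z/N\Z)^2$ \cite{cohen2d}; see Li--Zhang \cite{lizhang} for higher dimensions. His multiplier is exact and comes from the arithmetic of roots of unity, which is not available for arbitrary nodes. In $\R^d$, Cohen \cite{cohen} constructed multipliers for sets that are porous on lines. Porosity forces the density to decay like a power of the scale, and it excludes sets that stay close to a line. Theorem \ref{thm:main} needs neither restriction, as Examples 2 and 3 below show.

\section{Lattice nodes and dispersive equations}
\label{sec:lattice}

When the nodes form a graph over a lattice, it is enough to look at lines. Let $E\subset\Z^d$ and $\tau\colon E\to\R$. For $v\in\Z^d\setminus\{0\}$, $B>0$, $\delta>0$, and a positive integer $J$, let $n(v,B,J,\delta)$ be the maximum, over $a\in\Z^d$, $t\in\R$, and $|\beta|\leq B$, of
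\[
\#\big\{0\leq j<J\colon a+jv\in E\text{ and }|\tau(a+jv)-t-\beta j|\leq\delta\big\}.
\]
We say that $\tau$ is {\it nonresonant} if
\begin{equation}
\label{eq:nonresonant}
\lim_{J\to\infty}\lim_{\delta\to0}\frac{n(v,B,J,\delta)}J=0\quad\text{for all }v\in\Z^d\setminus\{0\}\text{ and }B>0.
\end{equation}

\begin{lemma}
\label{lem:graph}
All section densities of the graph $\{(a,\tau(a))\colon a\in E\}\subset\R^{d+1}$ vanish if and only if $\tau$ is nonresonant.
\end{lemma}

This is proved in Section \ref{proof:graph}. The graph is separated, and every nonempty open set contains a small ball. Theorem \ref{thm:main} therefore gives the following statement at once.

\begin{theorem}[Observability from all open sets]
\label{thm:dispersive}
Let $E\subset\Z^d$ and $\tau\colon E\to\R$. Then $\tau$ is nonresonant if and only if, for every nonempty open $U\subset\T^d\times\R$, there is a $c_U>0$ such that
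\[
\int_U\Big|\sum_{a\in E}u_a\,e^{2\pi i(a\cdot x+\tau(a)t)}\Big|^2dx\,dt\geq c_U|u|_2^2\quad\text{for all }u\in\ell^2(E).
\]
\end{theorem}

Three special cases are worth recording. Their short proofs are in Section \ref{proof:cor}.

\begin{corollary}[Lacunary Fourier series]
\label{cor:lattice}
For $E\subset\Z^d$, the following are equivalent.
\begin{enumerate}
\item[(a)] For every nonempty open $U\subset\T^d$, there is a $c_U>0$ such that $\|f\|_{L^2(U)}\geq c_U\|f\|_{L^2(\T^d)}$ for all $f\in L^2(\T^d)$ with spectrum in $E$.
\item[(b)] For every $v\in\Z^d\setminus\{0\}$, we have $\sup_{a\in\Z^d}\#\{0\leq j<J\colon a+jv\in E\}=o(J)$ as $J\to\infty$.
\end{enumerate}
\end{corollary}

\begin{corollary}[Few collinear points]
\label{cor:collinear}
If $E\subset\Z^d$ has at most $r$ points on every line, then Corollary \ref{cor:lattice}(a) holds with a constant that depends only on $d$, $r$, and $U$.
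\end{corollary}

\begin{corollary}[Polynomial dispersion]
\label{cor:polynomial}
Let $\tau$ be a real polynomial and $E=\Z^d$. Observability from every nonempty open set fails if and only if there exist $v\in\Z^d\setminus\{0\}$ and a sequence $a_i\in\Z^d$ such that $\partial_v\tau(a_i)$ is bounded and $\partial_v^r\tau(a_i)\to0$ for every $r\geq2$.
\end{corollary}

A few examples illustrate the criterion.

\begin{enumerate}
\item {\it Points on a line.} The set $\Z\times\{0\}$ has $\calD_2=0$ and $\calD_1>0$. It is not stable at all bandwidths.

\item {\it Points near an irrational line.} Let $E$ consist of the points of $\Z^2$ within distance one of a line with irrational slope. For each $v$, a progression with step $v$ has a bounded number of terms in $E$. So $E$ is stable at all bandwidths, although it has positive density in a tube. The limit $\delta\to0$ in the definition of $\calD_k$ cannot be omitted.

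\item {\it Gaussian primes.} Fix $v\in\Z[i]\setminus\{0\}$. Let $p\equiv1\pmod4$ be a rational prime that does not divide $|v|^2$, and let $\pi_p$ be a Gaussian prime above it. Then $\pi_p$ divides $a+jv$ for exactly one class of $j$ modulo $p$, and at most four such terms are prime. The product of the factors $1-1/p$ tends to zero, so the Chinese remainder theorem gives condition (b) of Corollary \ref{cor:lattice}. Hence the Gaussian primes are stable at all bandwidths. There are on the order of $R^2/\log R$ of them in $B_R$, so they satisfy neither a linear counting bound nor a porosity condition.

\item {\it Quadratic forms.} By Corollary \ref{cor:polynomial}, a real quadratic form $\tau$ is observable from every open set if and only if $\tau(v)\neq0$ for all $v\in\Z^d\setminus\{0\}$. This includes indefinite forms such as $a_1^2+a_2^2-\sqrt2\,a_3^2$, and no Diophantine condition is needed. More generally, it suffices that the leading homogeneous part of $\tau$ has degree at least two and has no nonzero integer root.
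\end{enumerate}

For $\tau(a)=|a|^2$, Theorem \ref{thm:dispersive} recovers the theorems of Haraux, Jaffard, and Komornik \cite{haraux,jaffard,komornik}. For lattice points on spheres, Corollary \ref{cor:collinear} recovers the theorem of Connes \cite{connes}, and it extends that theorem to all strictly convex hypersurfaces. Those arguments exploit the clustering of lattice points on a particular surface. Anantharaman, Fermanian-Kammerer, and Maci\`a \cite{afm} treat more general smooth symbols by semiclassical methods, under conditions on the Hessian. Our criterion assumes no regularity of $\tau$ and is also necessary. On the other hand, for the sphere and the paraboloid, \cite{gmz,lebalch} give explicit constants and \cite{burq} allows potentials and rougher sets. We do not improve those results.

\section{Proofs of theorems}
\label{sec:proofthm}

\subsection{Proof of Theorem \ref{thm:necessary}}
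\label{proof:necessary}

Let $r:=\lceil4\pi emR\rceil$, and suppose that $N_k(R,\delta)>r^k$. Choose $r^k+1$ nodes within distance $\delta$ of a $k$-disc of radius $R$. After a translation, the disc is centered at the origin. Let $x'$ be the point of the disc closest to the node $x$. There are at most $r^k$ monomials of degree less than $r$ in $k$ variables. Hence some unit vector $u$ on the chosen nodes satisfies $\sum_xu_xp(x')=0$ for all polynomials $p$ of degree less than $r$.

For $|\omega|\leq m$, the function $e^{-2\pi i\omega\cdot x'}$ differs from its Taylor polynomial of degree $r-1$ by at most $(2\pi mR)^r/r!\leq2^{-r}$. Therefore
\[
|\hat u(\omega)|\leq\sqrt{r^k+1}\,\big(2^{-r}+2\pi m\delta\big)\quad\text{for }|\omega|\leq m.
\]
If $R$ is large and $\delta$ is small in terms of $R$, this contradicts $\sigma_{\min}(\calF_{B_m,\calX})>0$. So $\lim_{\delta\to0}N_k(R,\delta)\leq r^k$ for all large $R$, which proves the theorem.

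\subsection{Proof of Theorem \ref{thm:reduction}}
\label{proof:reduction}

We first record an upper bound. Let $h\geq0$ be a smooth function with integral one, supported in the ball of radius $\min\{\Delta/3,1/(4m)\}$. Then $|\hat h|\geq\frac12$ on $B_{m/2}$, and the translates of $h$ by the nodes have disjoint supports. By Plancherel's theorem,
\begin{equation}
\label{eq:bessel}
\|\hat u\|_{L^2(B_{m/2})}\leq C_1|u|_2,\qquad C_1:=2\|h\|_{L^2},
\end{equation}
for every finitely supported $u$ on $\calX$. Choose $\epsilon>0$ such that
\[
\epsilon\leq\tfrac12,\qquad\epsilon\leq\frac{m\delta}4,\qquad(1+C_1)\sqrt{2\epsilon}<\sigma .
\]
Let $C_0$ and $\theta(k,\epsilon)$ be the constants of Proposition \ref{prop:localization} in dimension $k$, and set $\theta:=(m/2)^k\,\theta(k,\epsilon)$.

Suppose that a finitely supported unit vector $u$ satisfies $\|\hat u\|_{L^2(B_m)}^2\leq e^{-C_0mR/2}$. We will reach a contradiction, and this proves the theorem. Let $u^\flat\in L^2(\R^d)$ be the function whose Fourier transform equals $\hat u$ on $B_m$ and vanishes elsewhere. Identify $A$ isometrically with $\R^k$, and let $\Pi\colon\R^d\to\R^k$ be $m/2$ times the orthogonal projection onto $A$. Let $\mu$ and $\nu$ be the images under $\Pi$ of the measures $\sum_x|u_x|^2\delta_x$ and $|u^\flat(x)|^2dx$.

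By assumption (b), Proposition \ref{prop:localization} applies to $\mu$ and $\nu$ with radius $mR/2$. It provides $g$ and $S$. The function $G:=g\circ\Pi$ has the form $G(x)=\int e^{2\pi i\omega\cdot x}d\lambda(\omega)$, where $\lambda$ is a finite measure supported in $B_{m/2}$. Thus $\hat{Gu}=\hat u*\lambda$, and on $B_{m/2}$ this coincides with the Fourier transform of $Gu^\flat$. Consequently,
\[
\|\hat{Gu}\|_{L^2(B_{m/2})}^2\leq\|Gu^\flat\|_{L^2(\R^d)}^2=\int|g|^2d\nu<\epsilon|Gu|_2^2 .
\]
In particular, $Gu\neq0$. Write $Gu=u'+u''$, where $u'$ is the part supported on $\Pi^{-1}(S)$. The proposition also gives $|u''|_2^2<\epsilon|Gu|_2^2$, so $|u'|_2\geq|Gu|_2/\sqrt2$. The support of $u'$ lies within distance $\delta/2+2\epsilon/m\leq\delta$ of an affine subspace $H\subset A$ of dimension $k-1$. Assumption (a) and \eqref{eq:bessel} now give
\[
\frac\sigma{\sqrt2}|Gu|_2\leq\|\hat{u'}\|_{L^2(B_{m/2})}\leq\|\hat{Gu}\|_{L^2(B_{m/2})}+C_1|u''|_2\leq(1+C_1)\sqrt\epsilon\,|Gu|_2 .
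\]
This contradicts the choice of $\epsilon$.

\subsection{Proof of Theorem \ref{thm:main}}
\label{proof:main}

Necessity follows by letting $m\to0$ in Theorem \ref{thm:necessary}. For sufficiency, let $\Delta$ be the separation of $\calX$. We prove the following claim by induction on $k\in\{0,\dots,d\}$: for each $m>0$, there are $\delta,\sigma>0$ such that
\[
\sigma_{\min}(\calF_{B_m,\,\calX\cap A^\delta})\geq\sigma\quad\text{for every affine subspace $A$ of dimension $k$}.
\]
The case $k=d$ is the theorem. For $k=0$, take $\delta=\Delta/3$, so that $\calX\cap A^\delta$ has at most one point.

Let $k\geq1$ and $m>0$. Take $\delta$ and $\sigma$ from the claim for $k-1$ and bandwidth $m/2$, and then take $\theta$ from Theorem \ref{thm:reduction}. Since $\calD_k(\calX)=0$, there are $R>0$ and $\delta'\in(0,\delta/2]$ such that $N_k(R,\delta')\leq\theta R^k$. Passing to a subset does not decrease $\sigma_{\min}$. Hence, for every $A$ of dimension $k$, the set $\calX\cap A^{\delta'}$ satisfies both assumptions of Theorem \ref{thm:reduction}. The claim for $k$ follows, with the constants $\delta'$ and $e^{-CmR}$.

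\subsection{Proofs of Corollaries \ref{cor:lattice}, \ref{cor:collinear}, and \ref{cor:polynomial}}
\label{proof:cor}

Corollary \ref{cor:lattice} is the case $\tau=0$ of Theorem \ref{thm:dispersive}. There the sums do not depend on $t$, and \eqref{eq:nonresonant} reduces to condition (b).

If Corollary \ref{cor:collinear} failed for some $U$, there would be finite sets $E_1,E_2,\dots$, each with at most $r$ points on a line, whose best constants tend to zero. Integer translations do not change these constants, so we may arrange that $\dist(E_i,E_{i'})\geq\max\{i,i'\}$ for $i\neq i'$. A progression with step $v$ and $J$ terms then meets at most $1+|v|\sqrt J$ of the sets with index greater than $\sqrt J$. It therefore contains $O_{v,r}(\sqrt J)$ points of $\bigcup_iE_i$. This union satisfies (b) but not (a) in Corollary \ref{cor:lattice}, a contradiction.

For Corollary \ref{cor:polynomial}, suppose first that $v$ and $a_i$ exist, with $|\partial_v\tau(a_i)|\leq B$. Taylor's formula gives $n(v,B,J,\delta)=J$ for all $J$ and $\delta$, so \eqref{eq:nonresonant} fails. Conversely, suppose that \eqref{eq:nonresonant} fails for some $v$ and $B$. Then there is a $J$ such that $n(v,B,J,\delta)>\max\{\deg\tau,1\}$ for every $\delta>0$. For the corresponding $a,t,\beta$, Lagrange interpolation shows that all coefficients of the polynomial $j\mapsto\tau(a+jv)-t-\beta j$ are $O(\delta)$, with a constant independent of $\delta$. Letting $\delta\to0$ produces the sequence $a_i$.

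\section{Proofs of propositions and lemmas}
\label{sec:prooflem}

\subsection{Proof of Proposition \ref{prop:ovals}}
\label{proof:ovals}

Let $\gamma\subset(-\frac14,\frac14)^2$ be the strictly convex closed curve on which $Q(x):=\cos2\pi x_1+\cos2\pi x_2-\frac32$ vanishes. For a large integer $n$, take points $\gamma_1,\dots,\gamma_n$ on it that are equally spaced in arclength, and let
\[
\calX:=\{n(\gamma_j+a)\colon1\leq j\leq n,\ a\in\Z^2\}.
\]
The separation is bounded below independently of $n$, and $\calD_2(\calX)=O(1/n)$. No three nodes on one oval are collinear. So for small $\delta$, the $\delta$-neighborhood of a line contains at most two nodes from each oval. A segment of length $2R$ comes near $O(1+R/n)$ ovals, which gives $\calD_1(\calX)=O(1/n)$.

Let $r:=\lfloor n/9\rfloor$. The trigonometric polynomials of degree at most $r$ in each variable include the products of $Q$ with those of degree at most $r-1$. Their restrictions to $\gamma$ thus span a space of dimension at most $(2r+1)^2-(2r-1)^2=8r<n$. Some nonzero measure on $\{\gamma_j\}$ annihilates them all. After dilation by $n$ and periodization, we obtain a periodic measure on $\calX$ whose spectrum is disjoint from $B_{1/9}$. Multiply it by a Schwartz function with spectrum in $B_{1/90}$ that does not vanish on its whole support. The result is a nonzero $u\in\ell^1(\calX)$ with $\hat u=0$ on $B_{1/10}$. Truncating $u$ shows that $\sigma_{\min}(\calF_{B_{1/10},\calX})=0$.

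\subsection{Proof of Lemma \ref{lem:weights}}
\label{proof:weights}

The function
\[
\log w(x)+b|x|^2=\frac1{2K}\log\int e^{4Kb\,x\cdot t-2Kb|t|^2}d\mu(t)
\]
is convex by H\"older's inequality. It lies above its tangent planes, which is the first inequality in \eqref{eq:weights}. The second follows from
\[
|F_{p,x}(\zeta+iy)|=w(x)e^{a\cdot\zeta-b|\zeta|^2}\,|p(x+\zeta+iy)|\,e^{b|y|^2}.
\]
Setting $\zeta=0$ here and taking the supremum over $x$, we conclude that
\[
\Phi_p(y)=\sup_{x\in\R^d}\ \log\sup_{\zeta\in\R^d}|F_{p,x}(\zeta+iy)|.
\]
Each $F_{p,x}$ is entire, and it is bounded when $y$ stays in a bounded set. Apply the three lines theorem to $z\mapsto F_{p,x}(\zeta+iy'+z(y''-y'))$ on the strip $0\leq\operatorname{Im}z\leq1$. It shows that the inner logarithm is convex in $y$. A supremum of convex functions is convex.

\subsection{Proof of Lemma \ref{lem:growth}}

Consider $D+1$ equally spaced nodes in $[-r,r]$, including the endpoints. At $z\in\C$, the moduli of their Lagrange polynomials add up to at most
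\[
\sum_{j=0}^D\frac{(|z|+r)^D}{(2r/D)^D\,j!\,(D-j)!}=\frac{D^D}{D!}\Big(1+\frac{|z|}r\Big)^D\leq e^D\Big(1+\frac{|z|}r\Big)^D .
\]
Interpolating in each variable, we obtain
\begin{equation}
\label{eq:remez}
|p(z)|\leq e^{dD}\Big(1+\frac{|z|}r\Big)^{dD}\max_{[-r,r]^d}|p|\quad\text{for all }p\in\calP_D,\ z\in\C^d.
\end{equation}

For (a), let $b=D/R^2$ and $\|p\|_b=1$. On $[-R,R]^d$ we have $w\geq e^{-4dD}$, so \eqref{eq:remez} gives $|p(z)|\leq\exp(5dD+dD|z|/R)$. Writing $t=|x|/R$, we also have $w(x)\leq\exp(-D(t-1)_+^2)$. Hence, for $|y|\leq R$,
\[
\Phi_p(y)\leq D\sup_{t\geq0}\big(6d+dt-(t-1)_+^2\big)+D\leq9d^2D .
\]
Since $\Phi_p$ is convex and vanishes at zero, $\log\|T_yp\|_b\leq\Phi_p(y)\leq9d^2DL/R$ for $|y|\leq L$.

For (b), let $x_0$ be an atom of largest mass, so that $w(x_0)\geq s^{-1/(2K)}$. By \eqref{eq:semigroup},
\[
|p(x_0+iy)|\leq s^{1/(2K)}e^{1+\sqrt d\,D}\quad\text{for }y\in[-D,D]^d .
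\]
Apply \eqref{eq:remez} with $r=D$ to $z\mapsto p(x_0+iz)$, and use $1+|x-x_0|/D\leq(2R/D)(1+|x|/R)$.

\subsection{Proof of Lemma \ref{lem:fekete}}

Let $J:=(D+1)^d$, and let $p_1,\dots,p_J$ be the monomials in $\calP_D$. Choose $x_1,\dots,x_J\in\R^d$ that maximize $|\det(p_i(x_j))|\prod_jw(x_j)$. The maximum is positive, and it is attained because $w$ has Gaussian decay. Let $\ell_j\in\calP_D$ be the real Lagrange polynomials, so that $\ell_j(x_j)=1$ and $\ell_j(x_i)=0$ for $i\neq j$. Cramer's rule and maximality give
\begin{equation}
\label{eq:feketemax}
|\ell_j(x)|\,w(x)\leq w(x_j)\quad\text{for all }x\in\R^d.
\end{equation}
Set $a_j:=\nabla\log w(x_j)$ and $F_j(z):=\ell_j(x_j+z)e^{a_j\cdot z-b\,z\cdot z}$. We apply Lemma \ref{lem:weights} to $\ell_j/w(x_j)$, which has norm one. Our assumptions then give $|F_j(z)|\leq e^2$ whenever $|\operatorname{Im}z|\leq L$. By Cauchy's estimates on discs of radius $L$,
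\[
|\nabla F_j|\leq\frac{e^2}L\ \text{ on }\R^d\quad\text{and}\quad|\nabla^2F_j(0)|\leq\frac{2de^2}{L^2}.
\]
Since $F_j(0)=1$ and $F_j(x_i-x_j)=0$ for $i\neq j$, the points $x_j$ are at least $L/e^2$ apart.

We next show that they are close to $\supp\mu$ on average. By \eqref{eq:feketemax}, the function $\log(\ell_jw)$ has a local maximum at $x_j$. The first and second order conditions read
\[
\nabla\ell_j(x_j)=-a_j\quad\text{and}\quad\nabla^2\ell_j(x_j)-|a_j|^2+\nabla^2\log w(x_j)\leq0 .
\]
The first of these gives $\nabla^2F_j(0)=\nabla^2\ell_j(x_j)-|a_j|^2-2bd$. Combining this with the second condition and Cauchy's estimate, we get
\begin{equation}
\label{eq:second}
\nabla^2\log w(x_j)+2bd\ \leq\ |a_j|^2+2bd-\nabla^2\ell_j(x_j)\ \leq\ \frac{2de^2}{L^2}.
\end{equation}
The numbers $\nabla^2\ell_j(x_j)$ are the diagonal entries of the operator $\nabla^2\colon\calP_D\to\calP_D$ in the basis $\{\ell_j\}$. This operator is nilpotent, so they add up to zero. Summing the second inequality in \eqref{eq:second} therefore yields
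\begin{equation}
\label{eq:trace}
\sum_{j=1}^J|a_j|^2\leq\frac{2de^2}{L^2}\,J .
\end{equation}

For $x\in\R^d$, consider the probability measure proportional to $e^{-2Kb|x-t|^2}d\mu(t)$. Let $\bar t(x)$ be its mean, and let $V(x)$ be the expectation of $|t-\bar t(x)|^2$. Differentiation gives
\[
\nabla\log w(x)=2b\,(\bar t(x)-x)\quad\text{and}\quad\nabla^2\log w(x)+2bd=8Kb^2V(x).
\]
We have $\dist(x,\supp\mu)^2\leq|\bar t(x)-x|^2+V(x)$. From \eqref{eq:second} and \eqref{eq:trace}, it follows that
\[
\sum_{j=1}^J\dist(x_j,\supp\mu)^2\leq\Big(\frac1{4b^2}+\frac1{8Kb^2}\Big)\frac{2de^2}{L^2}\,J\leq\frac{6dJ}{(bL)^2}.
\]
Hence at least $J/2$ of the points lie within distance $\sqrt{12d}/(bL)$ of an atom. Because they are $L/e^2$ apart and $bL^2\leq1$, each atom accounts for at most $(C/(bL^2))^d$ of them. Thus $J\leq2s\,(C/(bL^2))^d$, as required.

\subsection{Proof of Lemma \ref{lem:wave}}

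Choose $p\in\calP_D$ and $|y_0|\leq L$ such that $\|p\|_b=1$ and $\|T_{y_0}p\|_b=e$. Write $\Phi=\Phi_p$. Convexity and $\Phi(0)=0$ imply
\begin{equation}
\label{eq:star}
\Phi(ty)\geq t\,\Phi(y)\quad\text{for all }t\geq1,\ y\in\R^d.
\end{equation}
By \eqref{eq:semigroup}, we have $\Phi(y)-2b|y|^2\leq1+|y|/L-b|y|^2$. So the left side attains its maximum at some $y_1$. Call the maximum $V$.

We first locate $y_1$. Using $\Phi(y_0)\geq1$ and \eqref{eq:star} with $t=1/(4bL^2)$, we find
\[
V\geq t-2bt^2L^2=\frac1{8bL^2}\geq1 .
\]
Then $1\leq1+|y_1|/L-b|y_1|^2$, so $|y_1|\leq1/(bL)$. For $t>1$, maximality and \eqref{eq:star} give $(t-1)\Phi(y_1)\leq2b(t^2-1)|y_1|^2$. Letting $t\to1$ shows that $\Phi(y_1)\leq4b|y_1|^2$. Hence $V\leq2b|y_1|^2$, and so $|y_1|\geq1/(4bL)$. The vector $\xi:=2by_1$ therefore satisfies $\frac1{2L}\leq|\xi|\leq\frac2L$.

Let $x_*$ be a point where $|T_{y_1}p|\,w$ is largest. Let $q$ be the multiple of $T_{y_1}p$ with $q(x_*)w(x_*)=1$, so that $\|q\|_b=1$. Since $y_1$ maximizes $\log\|T_yp\|_b-b|y|^2$,
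\[
\log\|T_yq\|_b\leq b|y_1+y|^2-b|y_1|^2=\xi\cdot y+b|y|^2 .
\]
By \eqref{eq:weights}, the entire function $H(z):=F_{q,x_*}(z)e^{i\xi\cdot z}$ satisfies $|H(z)|\leq e^{2b|\operatorname{Im}z|^2}$, and $H(0)=1$. Cauchy's estimate on discs of radius $b^{-1/2}$ bounds its real directional derivatives on $\R^d$ by $e^2\sqrt b$. Thus, for real $\zeta$,
\[
|F_{q,x_*}(\zeta)-e^{-i\xi\cdot\zeta}|=|H(\zeta)-1|\leq8\sqrt b\,|\zeta| .
\]
Finally, let $U(\zeta):=q(x_*+\zeta)w(x_*+\zeta)$. We have $|U|\leq1$. The first inequality in \eqref{eq:weights} shows that $U(\zeta)$ is $F_{q,x_*}(\zeta)$ times a real number that is at least one. Consequently,
\[
|U(\zeta)-F_{q,x_*}(\zeta)|=|U(\zeta)|-|H(\zeta)|\leq1-|H(\zeta)|\leq8\sqrt b\,|\zeta| .
\]
Adding the last two estimates completes the proof.

\subsection{Proof of Lemma \ref{lem:peak}}
\label{proof:peak}

With $U$ as above, $(Pw^K)(x_*+\zeta)$ is the average of the numbers $U(\zeta)^j\,\overline{U(\zeta)}{}^{K-j}$ for $0\leq j\leq K$. Define
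\[
E(t):=\frac1{K+1}\sum_{j=0}^Ke^{i(K-2j)t}=\frac{\sin((K+1)t)}{(K+1)\sin t}.
\]
Since $|U|\leq1$, Lemma \ref{lem:wave} gives $|(Pw^K)(x_*+\zeta)-E(\xi\cdot\zeta)|\leq16K\sqrt b\,|\zeta|\leq16|\zeta|/L$. Therefore
\begin{equation}
\label{eq:model}
\big\|(fw^K)(x_*+\zeta)-\varphi(\zeta)E(\xi\cdot\zeta)\big\|_{L^2(d\zeta)}\leq\frac CL .
\end{equation}

Write $\zeta_1:=\xi\cdot\zeta/|\xi|$. If $|\zeta_1|\leq1/(4L)$, then $(K+1)|\xi\cdot\zeta|\leq1$, so $|E(\xi\cdot\zeta)|\geq\frac12$. Also $|\varphi|\geq\frac12$ on $B_{1/(2\pi)}$. Hence the $L^2$ norm of $\varphi(\zeta)E(\xi\cdot\zeta)$ is at least $cL^{-1/2}$. For large $L$, this and \eqref{eq:model} prove the first inequality.

If $\epsilon<|\zeta_1|\leq L/2$, then $\epsilon/(2L)\leq|\xi\cdot\zeta|\leq1$, so $|E(\xi\cdot\zeta)|\leq4/(\epsilon L)$. If $|\zeta_1|>L/2$, then $|E(\xi\cdot\zeta)|\leq1\leq2|\zeta|/L$. The $L^2$ norm of $\varphi(\zeta)E(\xi\cdot\zeta)$ over $\{|\zeta_1|>\epsilon\}$ is thus at most $C/(\epsilon L)$. Together with \eqref{eq:model}, this proves the second inequality.

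\subsection{Proof of Proposition \ref{prop:localization}}
\label{proof:localization}

We will choose an integer $L$, then a small $\gamma>0$, and finally $\theta\leq1$, all in terms of $d$ and $\epsilon$. Since $\mu\neq0$, we have $\theta R^d\geq1$. By decreasing $\theta$, we may therefore assume that $R$ is as large as we wish in terms of $d$, $\epsilon$, $L$, and $\gamma$.

{\it The window.} Fix $R_0,C_2\geq1$ such that $(1+|x|)|\varphi(x)|$ is at most $C_2$ everywhere and at most $e^{-1}$ for $|x|\geq R_0$. Set $C_0:=2+2\log C_2$ and
\[
M:=\lfloor R/R_0\rfloor,\qquad\psi(x):=\varphi(x/M)^M,\qquad\rho(x):=(1+|x|/M)^M .
\]
The function $\psi$ has spectrum in $B_{1/2}$, and $|\psi|\geq\frac12$ on $B_{1/(2\pi)}$. We have $|\psi|^2\rho\leq C_2^{2M}/\rho$ everywhere and $|\psi|^2\rho\leq e^{-2M}/\rho$ outside $B_R$. Also $\int\rho^{-1}\leq C$ once $M\geq d+1$. For $a\in\R^d$, define
\begin{align*}
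I(a)&:=\int_{|x-a|\leq R}|\psi(x-a)|^2d\mu(x),\\
I'(a)&:=\int_{|x-a|>R}(|\psi|^2\rho)(x-a)\,d\mu(x)+\int(|\psi|^2\rho)(x-a)\,d\nu(x).
\end{align*}
Fubini's theorem and the bound on $\|\nu\|$ give $\int I\geq c\|\mu\|$ and $\int I'\leq Ce^{-2M}\|\mu\|$. As $M$ is large, some $a$ satisfies $I'(a)<e^{-M}I(a)$. After translating both measures, we may assume that $a=0$. Put
\[
\mu_0:=\frac{|\psi|^2\,\mu|_{B_R}}{I(0)}\quad\text{and}\quad\nu_0:=\frac{|\psi|^2\,(\mu|_{\R^d\setminus B_R}+\nu)}{I(0)} .
\]
Then $\mu_0$ is a probability measure on $B_R$ with $s\leq\theta R^d$ atoms, and $\int\rho\,d\nu_0\leq e^{-M}$.

{\it The polynomial.} We apply the lemmas of Section \ref{sec:main} to $\mu_0$. Take $L\geq2$ so large that Lemma \ref{lem:peak} applies and its constants satisfy $C/(\epsilon L)^2\leq\epsilon c/(3L)$. Denote this last number by $\kappa$. Set $K: = L^2$ and $D:=\lceil\gamma R\rceil$. For large $R$, we have $D\leq2\gamma R$ and $D/R^2<L^{-6}$.

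If $\gamma$ is small, Lemma \ref{lem:growth}(a) gives $\Gamma(D/R^2)<e$. If $\theta$ is small in terms of $\gamma$ and $L$, then $D$ exceeds the bound $CL^4s^{1/d}$ of Lemma \ref{lem:fekete} for $b=L^{-6}$, so $\Gamma(L^{-6})>e$. By continuity, $\Gamma(b)=e$ for some $b\in[D/R^2,L^{-6}]$. For this $b$, Lemmas \ref{lem:wave} and \ref{lem:peak} provide $P$, $f$, and a slab $S_0$ of half-width $\epsilon$ such that
\begin{equation}
\label{eq:margin}
\epsilon\int|f|^2w^{2K}-\int_{\R^d\setminus S_0}|f|^2w^{2K}\geq2\kappa .
\end{equation}

{\it The error term.} Let $G(\eta):=e^{-2Kb|\eta|^2}$ and $T:=2KdD$. If $\gamma$ is small, then $T\leq M$. Since $|P|\leq|q|^K$ on $\R^d$, Lemma \ref{lem:growth}(b) gives
\[
|P(x+\eta)|^2\leq s\Big(\frac C\gamma\Big)^T\Big(1+\frac{|x+\eta|}R\Big)^T\leq s\Big(\frac C\gamma\Big)^T\rho(x)\,e^{T|\eta|/R}.
\]
Because $b\geq D/R^2$, we also have $G(\eta)e^{T|\eta|/R}\leq e^{T^2/(8KbR^2)}\leq e^{Kd^2D/2}$. Integrating first in $\eta$, we obtain
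\begin{equation}
\label{eq:error}
\iint G(\eta)\,|f(x+\eta)|^2\,d\eta\,d\nu_0(x)\leq\|\varphi\|_{L^2}^2\,R^d\Big(\frac C\gamma\Big)^Te^{Kd^2D/2}\,e^{-M}.
\end{equation}
Now $D\leq2\gamma R$, $M\geq R/(2R_0)$, and $\gamma\log(C/\gamma)\to0$ as $\gamma\to0$. We may thus fix $\gamma$, in terms of $d$ and $L$, so that the right side of \eqref{eq:error} is at most $CR^de^{-M/2}$. This is less than $\kappa$ when $R$ is large.

{\it The translation.} Since $w^{2K}=G*\mu_0$, the inequalities \eqref{eq:margin} and \eqref{eq:error} imply that
\[
\int G(\eta)\Big[\epsilon\int|f(x+\eta)|^2d\mu_0(x)-\int_{x+\eta\notin S_0}|f(x+\eta)|^2d\mu_0(x)-\int|f(x+\eta)|^2d\nu_0(x)\Big]d\eta>0 .
\]
Choose an $\eta$ for which the bracket is positive, and set
\[
g(x):=\psi(x)\,f(x+\eta)=\psi(x)\,P(x+\eta)\,\varphi(x+\eta-x_*),\qquad S:=S_0-\eta .
\]
Multiplication by a polynomial does not enlarge the spectrum, so $g$ is a Schwartz function in $\calW(B_1)$. By the definitions of $\mu_0$ and $\nu_0$,
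\[
\int_{\R^d\setminus S}|g|^2d\mu+\int|g|^2d\nu<\epsilon\,I(0)\int|f(x+\eta)|^2d\mu_0(x)\leq\epsilon\int|g|^2d\mu .
\]

\subsection{Proof of Lemma \ref{lem:graph}}
\label{proof:graph}

Let $\calX$ be the graph. The points counted by $n(v,B,J,\delta)$ lie within distance $\delta$ of a segment of length at most $J(|v|+B)$. So $\calD_1(\calX)=0$ implies \eqref{eq:nonresonant}.

Conversely, suppose that $\calD_k(\calX)>\alpha>0$ for some $k$. Then there are arbitrarily large $R$ such that, for every $\delta>0$, some $k$-disc of radius $R$ has $\lceil\alpha R^k\rceil$ nodes in its $\delta$-neighborhood. Fix such an $R$. Translate each of these configurations so that one of its nodes is the origin, and let $\delta\to0$. Along a subsequence, the integer coordinates are constant, while the last coordinates and the discs converge. The limit is a set $Z\subset B_{2R}$ of $\lceil\alpha R^k\rceil$ points. It lies in a $k$-dimensional linear subspace $V$, and its points have distinct projections in $\Z^d$.

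Let $V'$ be the projection of $V$ to $\R^d$. If $\dim V'<k$, then $\#Z=O(R^{k-1})$, which is impossible for large $R$. So $V$ is the graph of a linear function $l$ on $V'$. Fix $B\geq1$ with $(4/B)^k<\alpha$. A subset of $V\cap B_{2R}$ whose points are more than $B$ apart has at most $(1+4R/B)^k$ elements. For large $R$, two points of $Z$ are therefore within distance $B$ of each other. Their difference is an integer multiple of $(v,l(v))$, where $v\in\Z^d\cap V'$ is primitive, $|v|\leq B$, and $|l(v)|\leq B$.

Distinct lines $a+\R v$ with $a\in\Z^d$ are at least $1/B$ apart. Hence the projection of $Z$ is covered by at most $(1+4RB)^{k-1}$ such lines in $V'$. One of them contains at least $\alpha'R$ of its points, where $\alpha'>0$ does not depend on $R$. Along this line, the last coordinate is an affine function of the step number, with slope $l(v)$. Returning to the approximating configurations, we conclude that
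\[
n(v,B,\lfloor4R\rfloor+1,\delta)\geq\alpha'R\quad\text{for every }\delta>0 .
\]
There are only finitely many possible $v$, so one of them occurs for arbitrarily large $R$. Thus \eqref{eq:nonresonant} fails.

\section*{Conclusion}

We have characterized the separated subsets of $\R^d$ that are sets of interpolation for every positive bandwidth. The only obstruction is a positive density of nodes along affine subspaces, measured in arbitrarily thin neighborhoods. For subsets and graphs over a lattice, this becomes a condition on arithmetic progressions, and it decides which dispersive equations on the torus are observable from all open sets.

Two questions are left open. The first is the description of interpolation sets at one fixed bandwidth, where Proposition \ref{prop:ovals} shows that curved varieties must play a role. The second concerns the size of the constants. Each step of our argument is effective, but iterating Theorem \ref{thm:reduction} over the dimension produces a tower of exponentials. For specific sets, such as lattice points on spheres, far better bounds are known.

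\end{document}
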